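\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\IC{\mathbb{C}}
\def\IH{\mathbb{H}}
\def\IR{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\proj}{\mathrm{proj}}

\begin{document}

\title[Lengths and Signatures of Reduced Curves]{Recovering the Length of a Reduced Curve\\ from Its Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rectifiable curves, Signature, Retracing, Length conjecture.}

\begin{abstract}
\noindent
A curve of finite length can be described by the sequence $(S_n)$ of its iterated integrals, its {\em signature}. This description forgets the excursions which the curve retraces completely, and a curve without such excursions is called {\em reduced}. The length conjecture of Hambly and Lyons, in the form given by Chang, Lyons and Ni, says that $(n!\,\|S_n\|)^{1/n}$ converges to the length for every reduced curve. In this paper we prove the conjecture. It holds in every real Banach space, without any regularity assumption, and for all tensor norms between the injective and the projective one. We also show that the convergence can be arbitrarily slow, even for simple planar curves.
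\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

A curve, understood as the motion of a point, carries more information than the set of points it visits. It also tells us in which order the points are visited and which parts are retraced. For a curve $\gamma:[0,1]\to V$ of finite length in a Banach space $V$, most of this information is stored in the iterated integrals
\[
S_n(\gamma)=\int_{0<t_1<\cdots<t_n<1} d\gamma(t_1)\otimes\cdots\otimes d\gamma(t_n),\qquad n\ge 1 .
\]
Their sequence is called the {\em signature} of $\gamma$. It was studied by Chen \cite{Che58} and is the basic object of rough path theory. The signature does not notice an excursion which goes out and comes back along the same way. Hambly and Lyons \cite{HL10} proved that nothing else is lost: in finite dimension, a curve without such ``tree-like'' pieces, a {\em reduced} curve, is determined by its signature up to translation and reparametrization. This was extended to Banach spaces and to rough paths in \cite{BGLY16}.

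If the signature determines a reduced curve, then it determines its length $l(\gamma)$, and it is natural to ask for a formula. The estimate $\|S_n(\gamma)\|\le l(\gamma)^n/n!$ is elementary. The {\em length conjecture} says that it is sharp on the exponential scale, that is,
\begin{equation}\label{eq-conj}
\lim_{n\to\infty}\big(n!\,\|S_n(\gamma)\|\big)^{1/n}=l(\gamma)
\end{equation}
for every reduced curve $\gamma$. The question goes back to \cite{HL10}, and Chang, Lyons and Ni \cite{CLN18} formulated it for Banach spaces with reasonable tensor norms.

The earlier positive results known to us restrict the direction of the curve. Hambly and Lyons \cite{HL10} treated Euclidean curves of constant speed with a sufficiently regular derivative. For the projective norm, a continuous derivative is enough (see Lyons and Xu \cite{LX17}). Boedihardjo and Geng \cite{BG23} proved \eqref{eq-conj} for the projective norm and for curves in the Euclidean plane whose direction satisfies local angle bounds. For arbitrary non-constant reduced curves, the super-multiplicativity found in \cite{CLN18} and the non-vanishing theorem of \cite{BG19} show that the limit exists and is positive, but they do not identify it.

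We will show that \eqref{eq-conj} is true in general (Theorem \ref{thm-main}). The space $V$ can be any real Banach space, and the formula holds already for the injective tensor norm, which is the smallest reasonable one. For example, for a reduced curve in $\IR^d$, the largest coordinate of $S_n(\gamma)$ determines in the limit the length of $\gamma$ in the maximum norm.

Zheng and Rettinger \cite{ZR12} compare a curve with what can be seen of it at finite resolution. On the one hand, a thin Z-shaped ``sweep'' cannot be told from a retraced segment as long as the resolution is fixed. They use this to separate classes of computable curves. On the other hand, no shortcut survives all resolutions. The shortest connection through a thin enough neighborhood of a simple curve must pass by the vertices of a given inscribed polygon in their order, and so the lengths of these connections converge to the length of the curve. We use the first half of this idea to show that there is no rate of convergence in \eqref{eq-conj} (Theorem \ref{thm-slow}). The second resembles one step of our proof. We measure shortest connections at increasing resolution, and we show that in the limit they pass through all vertices of any inscribed polygon.

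These connections are measured by the development of the magnified curve in hyperbolic space, a tool introduced for this problem in \cite{HL10}. Unlike the earlier proofs, we never follow the direction of the developed curve. Instead we let the magnification be a complex number. A half-plane argument in the style of Ahlfors and Heins \cite{AH49} then shows that the rescaled hyperbolic distances converge to the distances of a tree, as in the degenerations studied in \cite{Bes88,Pau88}, and that this tree still remembers the curve. To reach arbitrary norms, we deform the hyperbolic development and carry its growth rate along the deformation by the maximum principle. The use of subharmonicity for lower bounds on growth rates goes back to Herman \cite{Her83}.

The sections are arranged as follows. Section \ref{sec-reduced} fixes the definitions and shows how sweeps hide length from the signature. Section \ref{sec-tree} contains two technical lemmas, one which excludes shortcuts and one about subharmonic functions. In Section \ref{sec-hilbert} we apply them to curves in Hilbert spaces. The length conjecture is proved in the last Section \ref{sec-main}.

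\section{Reduced Curves and Their Signatures}\label{sec-reduced}

Throughout the paper, $V$ is a real Banach space and a {\em curve} is a continuous map $\gamma:[0,1]\to V$ of finite length. The length $l(\gamma)$ is the supremum of the lengths $\sum_j\|\gamma(t_j)-\gamma(t_{j-1})\|$ of the inscribed polygons. Restrictions to closed subintervals are called curves as well.

On the $n$-th tensor power of $V$, the {\em projective} norm is the largest norm with $\|v_1\otimes\cdots\otimes v_n\|=\|v_1\|\cdots\|v_n\|$. The {\em injective} norm of a tensor $T$ is the supremum of $|(\xi_1\otimes\cdots\otimes\xi_n)(T)|$ over all functionals $\xi_j\in V^*$ of norm at most $1$. A norm is called {\em reasonable} if it lies between these two. The Hilbert--Schmidt norm over a Hilbert space is an example.

The tensor $S_n(\gamma)$ is a Riemann--Stieltjes integral in the completed projective tensor power. We write
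\[
S(\gamma;\xi_1,\dots,\xi_n)=\int_{0<t_1<\cdots<t_n<1}d\xi_1(\gamma(t_1))\cdots d\xi_n(\gamma(t_n))
\]
and put
\[
a_n(\gamma)=n!\,\|S_n(\gamma)\|_{\inj}=n!\sup_{\|\xi_j\|\le 1}|S(\gamma;\xi_1,\dots,\xi_n)| .
\]
For every reasonable norm we then have
\begin{equation}\label{eq-sandwich}
a_n(\gamma)\le n!\,\|S_n(\gamma)\|\le n!\,\|S_n(\gamma)\|_{\proj}\le l(\gamma)^n .
\end{equation}
The signature is invariant under monotone changes of the parameter, and the signature of a concatenation is determined by the signatures of its parts (Chen's identity).

Remember that a metric space is a {\em real tree} if any two distinct points are joined by exactly one arc and this arc is isometric to an interval. We describe retracing as in \cite{BGLY16}.

\begin{defi}\label{def-reduced}
Let $\gamma$ be a curve and let $s<t$.
\begin{enumerate}[(1)]
\item The restriction of $\gamma$ to $[s,t]$ is {\em tree-like} if it equals $\psi\circ\varphi$, where $\varphi$ is a continuous map of $[s,t]$ into a real tree with $\varphi(s)=\varphi(t)$, and $\psi$ is a continuous map from the range of $\varphi$ to $V$.
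\item The curve $\gamma$ is {\em reduced} if it is constant on every interval on which it is tree-like.
\end{enumerate}
\end{defi}

Every injective curve is reduced, but a reduced curve may cross itself and may run through a loop many times. A tree-like curve has the signature of a constant curve \cite{HL10,BGLY16}. So a tree-like piece can be deleted without changing the signature, and a curve of minimal length among those of a given signature is reduced. Thus Definition \ref{def-reduced} covers the curves called reduced in \cite{HL10}.

The following observation is due to Chang, Lyons and Ni \cite{CLN18}.

\begin{prop}\label{prop-super}
For every curve $\gamma$ and all $n,k\ge1$, we have $a_{n+k}(\gamma)\ge a_n(\gamma)\,a_k(\gamma)$.
\end{prop}
\proof
The product $S(\gamma;\xi_1,\dots,\xi_n)\,S(\gamma;\eta_1,\dots,\eta_k)$ is the sum of the $\binom{n+k}{n}$ iterated integrals belonging to the shuffles of the two lists of functionals. If all functionals have norm at most $1$, then each term is bounded in absolute value by $a_{n+k}(\gamma)/(n+k)!$.
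\qed

Before looking for lower bounds, let us see what stands in their way. We insert into a segment the Z-shaped sweeps of \cite{ZR12}, and make each of them so thin that a long initial part of the signature takes it for a retracing.

\begin{thm}\label{thm-slow}
Let $(\varepsilon_n)$ be a sequence of positive numbers converging to $0$. There is an injective curve $\gamma$ in the Euclidean plane such that
\[
n!\,\|S_n(\gamma)\|_{\proj}\le (l(\gamma)-\varepsilon_n)^n
\]
for all sufficiently large $n$.
\end{thm}
\proof
Choose positive integers $N_1<N_2<\cdots$ such that $\varepsilon_n\le 2^{1-k}$ for $n\ge N_k$. Put
\[
p_k=1-2^{1-k}\qquad\mbox{and}\qquad w_k=\frac{2^{-k}}{4N_{k+1}12^{N_{k+1}}} .
\]
During the time interval $[p_k,p_{k+1}]$, let $\gamma$ run through the polygon
\[
[(p_k,0),\ (p_{k+1},w_k),\ (p_k,-w_k),\ (p_{k+1},0)] ,
\]
and let $\gamma(1)=(1,0)$. Then $\gamma$ is continuous and injective. Its $k$-th sweep has a length between $3\cdot2^{-k}$ and $6\cdot 2^{-k}$, so $L=l(\gamma)$ lies between $3$ and $6$.

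Let $\beta_k$ be obtained from $\gamma$ by setting the second coordinate to $0$ on $[p_k,1]$. A curve inside a straight line has the same signature as the segment between its endpoints. Therefore $\beta_k$ has the signature of a curve of length at most $L-2^{2-k}$. Moreover, $l(\beta_k)\le 6$ and $l(\gamma-\beta_k)=4\sum_{j\ge k}w_j$. Exchanging the factors of the iterated integral one at a time, we obtain
\[
\|S_n(\gamma)-S_n(\beta_k)\|_{\proj}\le l(\gamma-\beta_k)\sum_{i=1}^n\frac{6^{i-1}}{(i-1)!}\,\frac{6^{n-i}}{(n-i)!}=l(\gamma-\beta_k)\frac{12^{n-1}}{(n-1)!}.
\]
For $N_k\le n<N_{k+1}$, the right side is at most $2^{1-k}/n!$. Since $L-2^{2-k}\ge1$, it follows that
\[
n!\,\|S_n(\gamma)\|_{\proj}\le (L-2^{2-k})^n+2^{1-k}\le (L-2^{1-k})^n\le (L-\varepsilon_n)^n .
\]
This proves the estimate for all $n\ge N_1$.
\qed

So there can be no quantitative version of \eqref{eq-conj} for all reduced curves, and we will only use reducedness after passing to a limit.

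\section{Tree Distances on a Curve}\label{sec-tree}

In this section we prepare this passage to the limit. We first describe the object which we want to obtain, and then prove the analytic lemma which will produce it.

\begin{defi}\label{def-tree-distance}
A {\em tree distance} for a curve $x$ is a continuous pseudometric $\tau$ on $[0,1]$ with the following properties.
\begin{enumerate}[(1)]
\item $\tau(s,t)\ge\|x(t)-x(s)\|$ for all $s,t$.
\item For all $t_1,t_2,t_3,t_4$, writing $\tau_{ij}=\tau(t_i,t_j)$, we have
\[
\tau_{12}+\tau_{34}\le\max\{\tau_{13}+\tau_{24},\ \tau_{14}+\tau_{23}\}.
\]
\end{enumerate}
\end{defi}

Item (2) is the {\em four-point condition}. A connected metric space which satisfies it is a real tree \cite[Chapter 3]{Eva08}. The next lemma resembles the argument by which shortcuts are excluded in \cite{ZR12}.

\begin{lem}\label{lem-shortcut}
Let $x$ be a reduced curve which is not constant on any non-trivial interval. Then $\tau(0,1)\ge l(x)$ for every tree distance $\tau$ for $x$.
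\end{lem}
\proof
Let $T$ be the metric space obtained from $([0,1],\tau)$ by identifying points of distance $0$, and let $\varphi:[0,1]\to T$ be the quotient map. It is continuous, so $T$ is connected and hence a real tree. By item (1) of Definition \ref{def-tree-distance}, there is a $1$-Lipschitz map $\psi$ on $T$ with $x=\psi\circ\varphi$.

If $\varphi(s)=\varphi(t)$ for some $s<t$, then $x$ is tree-like on $[s,t]$ and hence constant there, which is excluded. Thus $\varphi$ parametrizes an arc, and this arc is isometric to an interval. For every partition $0=t_0<\cdots<t_m=1$ we conclude that
\[
\tau(0,1)=\sum_{j=1}^m\tau(t_{j-1},t_j)\ge\sum_{j=1}^m\|x(t_j)-x(t_{j-1})\| .
\]
The supremum of the right side is $l(x)$.
\qed

The four-point condition involves six distances. We will get each of them as a growth rate, and we need all six rates to be attained along one and the same sequence. This is a weak form of the theorem of Ahlfors and Heins \cite{AH49}, and we include a proof. For the standard facts on subharmonic functions used here and below, see \cite{Ran95}.

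\begin{lem}\label{lem-halfplane}
Let $u_1,\dots,u_k:\IC\to\IR$ be continuous subharmonic functions with $u_j(\lambda)\le M|\re\lambda|$ for some constant $M$, and let
\[
\tau_j=\sup_{\re\lambda>0}\frac{u_j(\lambda)}{\re\lambda}.
\]
Then there is a sequence of real numbers $r_i\to\infty$ such that $u_j(r_i)/r_i\to\tau_j$ for every $j\le k$.
\end{lem}
\proof
The functions $v_j(\lambda)=\tau_j\re\lambda-u_j(\lambda)$ are superharmonic, and they are non-negative on the closed right half-plane. Let $v=v_1+\cdots+v_k$. It suffices to show that $\liminf_{r\to\infty}v(r)/r=0$.

First we claim that the means
\[
m_j(r)=\frac1r\int_{-\pi/2}^{\pi/2}v_j(re^{i\theta})\cos\theta\,d\theta
\]
converge to $0$. Given $\eta>0$, there is a point $\lambda_0$ with $\re\lambda_0>0$ and $v_j(\lambda_0)\le\eta\re\lambda_0$. For $r>|\lambda_0|$, consider the right half of the disc $|\lambda|<r$. The harmonic measure at $\lambda_0$ has, on its circular side, the density
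\[
P_r(\theta)=\frac2\pi\cdot\frac{(r^2-|\lambda_0|^2)\,r\,\re\lambda_0\,\cos\theta}{|re^{i\theta}-\lambda_0|^2\,|re^{i\theta}+\overline{\lambda_0}|^2}
=\Big(\frac2\pi+o(1)\Big)\frac{\re\lambda_0\,\cos\theta}{r}
\]
as $r\to\infty$, uniformly in $\theta$. This follows from the Poisson kernel of the disc by odd reflection. Since $v_j$ is superharmonic and non-negative on the straight side, we have $v_j(\lambda_0)\ge\int v_j(re^{i\theta})P_r(\theta)\,d\theta$. Hence $\limsup_r m_j(r)\le\pi\eta/2$, and the claim follows.

Now suppose that there are $c,R>0$ with $v(r)\ge cr$ for all real $r\ge R$. The function $h(\lambda)=c(\re\lambda-R)-v(\lambda)$ is subharmonic. It is non-positive on the imaginary axis and on the positive real axis, and it is at most $c|\lambda|$ on the right half-plane. The Phragm\'en--Lindel\"of principle, applied to the two quadrants, gives $h\le0$ on the right half-plane. But then $\liminf_r\sum_j m_j(r)\ge c\pi/2$, which contradicts the claim.
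\qed

\section{Curves in Hilbert Spaces}\label{sec-hilbert}

We now construct a tree distance for any curve in a real Hilbert space $H$, whose norm we denote by $|\cdot|$. Let $x:[0,1]\to H$ have constant speed $\sigma=l(x)>0$. Then $x$ is the integral of its derivative, and $|x'|=\sigma$ almost everywhere.

Let $\mathcal H$ be the complexification of $\IR\oplus H$, and let $A$ be a bounded linear map from $H$ to the bounded operators on $\mathcal H$. For $s\le t$ and $\lambda\in\IC$, the {\em development} of $x$ with respect to $A$ is the solution of
\[
\frac{\partial}{\partial t}Y_{s,t}(\lambda)=\lambda\,Y_{s,t}(\lambda)\,A(x'(t)),\qquad Y_{s,s}(\lambda)=I .
\]
It is invertible, satisfies $Y_{r,t}=Y_{r,s}Y_{s,t}$ for $r\le s\le t$, and is given by the everywhere convergent series
\begin{equation}\label{eq-series}
Y_{s,t}(\lambda)=I+\sum_{n\ge1}\lambda^n\int_{s<t_1<\cdots<t_n<t}A(dx(t_1))\cdots A(dx(t_n)) .
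\end{equation}
In particular, $\log\|Y_{s,t}(\lambda)\|$ is a continuous subharmonic function of $\lambda$.

In this section we use the {\em hyperbolic development} of \cite{HL10}. It belongs to the map $A=F$ defined by
\[
F(v)(a,w)=(\langle w,v\rangle,\ av)\qquad\mbox{for }(a,w)\in\IR\oplus H .
\]
The operator $F(v)$ is self-adjoint, and both its norm and its largest eigenvalue are $|v|$. The derivative of $YY^*$ with respect to $t$ is $2\re\lambda\cdot YF(x')Y^*$, and therefore
\begin{equation}\label{eq-strip}
\log\|Y_{s,t}(\lambda)\|\le\sigma(t-s)\,|\re\lambda| .
\end{equation}

Let $J(a,w)=(a,-w)$. Then $JF(v)J=-F(v)$. It follows that, for real $r$, the operator $Y_{s,t}(r)$ preserves the form $a^2-|w|^2$. So it is an isometry of the hyperbolic space
\[
\IH=\{(a,w):\ a>0,\ a^2-|w|^2=1\} .
\]
Denote the distance of $\IH$ by $d$ and let $o=(1,0)$. We have
\begin{equation}\label{eq-distance}
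d(o,Y_{s,t}(r)o)=\log\|Y_{s,t}(r)\| .
\end{equation}
Indeed, let $\delta$ be the left side and write $Y_{s,t}(r)o=(\cosh\delta,e\sinh\delta)$ with a unit vector $e$. Then $\exp(-\delta F(e))Y_{s,t}(r)$ fixes $o$ and is therefore orthogonal, while $\exp(\delta F(e))$ has norm $\exp\delta$.

Any four points of $\IH$ lie in a hyperbolic subspace of dimension at most three. Hence $d$ satisfies the four-point condition up to an absolute additive constant \cite[Chapter III.H]{BH99}.

\begin{thm}\label{thm-hilbert}
Let $x$ be a reduced curve of constant speed $\sigma>0$ in a real Hilbert space, and let $Y$ be its hyperbolic development. Then there are real numbers $r_i\to\infty$ such that
\[
\frac1{r_i}\log\|Y_{0,1}(r_i)\|\to\sigma .
\]
\end{thm}
\proof
For $s\le t$ define
\[
\tau(s,t)=\tau(t,s)=\sup_{\re\lambda>0}\frac{\log\|Y_{s,t}(\lambda)\|}{\re\lambda}.
\]
We show that $\tau$ is a tree distance for $x$. By \eqref{eq-strip}, we have $\tau(s,t)\le\sigma(t-s)$. By \eqref{eq-series}, we have $Y_{s,t}(r)=I+rF(x(t)-x(s))+O(r^2)$. Letting the real number $r$ decrease to $0$, we find that
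\[
\tau(s,t)\ge|x(t)-x(s)| .
\]

Next fix four parameters. For real $r$, consider the corresponding points $y_t(r)=Y_{0,t}(r)o$ of $\IH$. By \eqref{eq-distance}, we have $d(y_s(r),y_t(r))=\log\|Y_{s,t}(r)\|$ for $s\le t$. Because of \eqref{eq-strip}, Lemma \ref{lem-halfplane} applies to the six functions $\log\|Y_{s,t}(\lambda)\|$ of the pairs of our parameters. It gives one sequence $r_i\to\infty$ such that
\[
d(y_s(r_i),y_t(r_i))/r_i\to\tau(s,t)
\]
for all six pairs. The triangle inequality passes to the limit. So does the four-point condition, whose additive error is divided by $r_i$. Thus $\tau$ is a pseudometric, it is continuous by the upper bound, and it is a tree distance.

Lemma \ref{lem-shortcut} now gives $\tau(0,1)\ge\sigma$, and hence $\tau(0,1)=\sigma$. A further application of Lemma \ref{lem-halfplane}, to the single function $\log\|Y_{0,1}(\lambda)\|$, yields the required sequence.
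\qed

This already settles the case of the projective norm over a Hilbert space, as far as the upper limit is concerned, because $\|Y_{0,1}(r)\|\le1+\sum_n r^n\|S_n(x)\|_{\proj}$. For smaller tensor norms, and for lengths which do not come from an inner product, we need other developments.

\section{Lengths of Reduced Curves in Banach Spaces}\label{sec-main}

In this section we prove the length conjecture. We will connect the hyperbolic development with an almost diagonal one, which is controlled by the injective norm of the signature. Along the way the largest eigenvalue stays simple, and this allows us to transport Theorem \ref{thm-hilbert} from one end to the other.

Let $\gamma$ be a non-constant reduced curve in $V$. Fix a partition $0=t_0<\cdots<t_m=1$, and let $P$ be the length of its inscribed polygon. By the Hahn--Banach theorem, there are functionals $\xi_1,\dots,\xi_m$ of norm at most $1$ with
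\[
\xi_j(\gamma(t_j)-\gamma(t_{j-1}))=\|\gamma(t_j)-\gamma(t_{j-1})\| .
\]
As the range of $\gamma$ is separable, we can add functionals $\xi_{m+1},\xi_{m+2},\dots$ of norm at most $1$ such that the whole sequence separates its points. Let $c_j=1$ for $j\le m$ and $c_j=2^{m-j}$ for $j>m$, and consider the curve
\[
x(t)=\big(c_j\,\xi_j(\gamma(t))\big)_{j\ge1}
\]
in the Hilbert space $H=\ell^2$. The map $\gamma(t)\mapsto x(t)$ is the restriction of a bounded linear operator, and it is a homeomorphism between the two compact ranges. Hence $x$ has finite length and is reduced. The curves $\gamma$ and $x$ are constant on the same intervals. After collapsing these intervals and changing the parameter, we can assume that $x$ has constant speed $\sigma>0$. This changes neither the signature of $\gamma$ nor the lengths of $\gamma$ and of the polygon.

For $v\in H$, let $N(v)=\max\{0,v_1,\dots,v_m\}$. Using the $j$-th coordinate on the $j$-th interval of the partition, we see that
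\begin{equation}\label{eq-polygon}
\int_0^1N(x'(t))\,dt\ge P .
\end{equation}

Index the standard basis of $\mathcal H$ by $0,1,2,\dots$, where $0$ belongs to the first summand of $\IR\oplus H$. For $z\in\IC$ define
\[
A_z(v)=F(v)+z\,D(v),\qquad\mbox{where }D(v)=\operatorname{diag}(0,v_1,\dots,v_m,0,0,\dots).
\]
Let $W_z(\lambda)$ be the development of $x$ over the whole interval $[0,1]$ with respect to $A_z$. It is holomorphic in $z$, and $W_0$ is the hyperbolic development. Our first lemma relates it to the signature of $\gamma$. We write $|c|$ for the $\ell^2$-norm of $(c_j)$.

\begin{lem}\label{lem-coefficients}
For $n\ge1$, the coefficient of $\lambda^n$ in $W_z(\lambda)$ has norm at most $(|z|+|c|)^n\,a_n(\gamma)/n!$.
\end{lem}
\proof
The matrix $A_z(x(t))$ has the entries $c_j\xi_j(\gamma(t))$ at the positions $(0,j)$ and $(j,0)$ for $j\ge1$, and the entries $z\,\xi_j(\gamma(t))$ at the positions $(j,j)$ for $1\le j\le m$. All other entries vanish. Let $M$ be the matrix with the entries $c_j$ and $|z|$ at these respective positions. It is the sum of $F(c)$ and of $|z|$ times an orthogonal projection, so $\|M\|\le|c|+|z|$.

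By \eqref{eq-series}, the $(a,b)$-entry of the coefficient of $\lambda^n$ is a sum over all chains of indices $a=i_0,i_1,\dots,i_n=b$. The term of a chain is an iterated integral $S(\gamma;\xi_{j_1},\dots,\xi_{j_n})$ multiplied by a number of absolute value $M_{i_0i_1}\cdots M_{i_{n-1}i_n}$. Summation and integration can be interchanged because $(M^n)_{ab}$ is finite and $\gamma$ has finite length. Thus the absolute value of the entry is at most $(M^n)_{ab}\,a_n(\gamma)/n!$. An entrywise bound by a non-negative matrix implies the same bound for the operator norms.
\qed

Next we look at the spectrum of $A_z(v)$. Fix a real number $Z\ge1$.

\begin{lem}\label{lem-spectrum}
There are constants $0<\rho<1$ and $C\ge1$ such that the following holds on the set $\Omega=\{z\in\IC:\operatorname{dist}(z,[0,Z])\le\rho\}$. For $z\in\Omega$ and $|v|=1$, the operator $A_z(v)$ has a simple eigenvalue $\mu(z,v)$ with these properties.
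\begin{enumerate}[\rm(1)]
\item The function $\mu$ is uniformly continuous, and it is holomorphic in $z$ in the interior of $\Omega$.
\item $\mu(0,v)=1$, and $\re\mu(z,v)\ge Z\,N(v)-1$ whenever $|z-Z|\le\rho$.
\item $\|\exp(tA_z(v))\|\le C\exp(t\re\mu(z,v))$ for all $t\ge0$.
\end{enumerate}
\end{lem}
\proof
Let first $z\in[0,Z]$. Then $A_z(v)$ is self-adjoint and of finite rank. On the subspace of codimension one where the coordinate of index $0$ vanishes, its quadratic form is that of $zD(v)$, and it is at most $zN(v)$ on unit vectors. By the min-max principle, at most one eigenvalue, counted with multiplicity, is larger than $zN(v)$.

There is such an eigenvalue. If $zN(v)=0$, then the quadratic form at the vector $(1,\delta v)$ is $2\delta+O(\delta^2)$, which is positive for small $\delta>0$. If $zN(v)>0$, then $N(v)=v_j>0$ for some $j\le m$. At the vector $(\delta,e_j)$ the form has the value $zv_j+2\delta v_j$, which exceeds $zv_j(1+\delta^2)$ for small $\delta>0$. We call this eigenvalue $\mu(z,v)$. Clearly $\mu(0,v)=1$.

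An orthogonal change of the coordinates with indices above $m$, independent of $z$, replaces $v$ by
\[
\hat v=\Big(v_1,\dots,v_m,\big(\textstyle\sum_{j>m}v_j^2\big)^{1/2},0,0,\dots\Big).
\]
So the spectrum depends only on $(z,\hat v)$. The map $v\mapsto\hat v$ is Lipschitz, and $\hat v$ ranges over a compact set. Hence there is a number $0<g\le1$ with $\mu(z,v)\ge zN(v)+g$ for all $z\in[0,Z]$ and all unit vectors $v$. Put $\rho=g/8$.

Now let $|z-z_0|\le\rho$ for some $z_0\in[0,Z]$, and write $\mu_0=\mu(z_0,v)$. The operator $A_z(v)$ differs by at most $\rho$ from the self-adjoint operator $A_{z_0}(v)$, whose spectrum consists of $\mu_0$ and of a subset of $[-Z-1,\mu_0-g]$. By standard perturbation theory \cite{Kat66}, $A_z(v)$ has one simple eigenvalue $\mu(z,v)$ within distance $\rho$ of $\mu_0$, and the rest of its spectrum lies within distance $\rho$ of $[-Z-1,\mu_0-g]$. This eigenvalue is the unique spectral point of largest real part, so it does not depend on the choice of $z_0$. It is continuous in $(z,\hat v)$ and holomorphic in $z$. This gives (1) by compactness, and the choice $z_0=Z$ gives (2).

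For (3), consider the circle of radius $g/2$ about $\mu_0$ and the boundary of the rectangle
\[
-Z-2\le\re\zeta\le\mu_0-g/2,\qquad|\operatorname{Im}\zeta|\le1 .
\]
Both contours have distance at least $g/2$ from the spectrum of $A_{z_0}(v)$. So the resolvent of $A_z(v)$ has norm at most $3/g$ on them. In the Cauchy integral for $\exp(tA_z(v))$, the circle contributes $\exp(t\mu(z,v))$ times a projection of norm at most $3/2$. The rectangle has bounded perimeter and lies in the half-plane $\re\zeta\le\re\mu(z,v)$. This proves (3).
\qed

We extend $\mu$ to all $v\ne0$ by $\mu(z,tv)=t\mu(z,v)$ for $t>0$, and define
\[
\Lambda(z)=\int_0^1\mu(z,x'(t))\,dt\qquad\mbox{for }z\in\Omega .
\]
This function is continuous on $\Omega$ and holomorphic in its interior. By Lemma \ref{lem-spectrum} and \eqref{eq-polygon},
\begin{equation}\label{eq-Lambda}
\Lambda(0)=\sigma\qquad\mbox{and}\qquad\re\Lambda(z)\ge ZP-\sigma\quad\mbox{for }|z-Z|\le\rho .
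\end{equation}
The development cannot grow faster than $\Lambda$ predicts.

\begin{lem}\label{lem-upper}
For real $r\to\infty$, we have
\[
\limsup_{r\to\infty}\ \max_{z\in\Omega}\Big(\frac1r\log\|W_z(r)\|-\re\Lambda(z)\Big)\le0 .
\]
\end{lem}
\proof
Let $\eta>0$. Choose a step function $y:[0,1]\to H$ with $|y|=\sigma$ which is so close to $x'$ in $L^1$ that
\[
\int_0^1|x'-y|\le\eta\qquad\mbox{and}\qquad\Big|\Lambda(z)-\int_0^1\mu(z,y)\Big|\le\eta\quad\mbox{for all }z\in\Omega .
\]
The second condition can be met because $\mu$ is bounded and uniformly continuous on the sphere in question.

Let $[s,t]$ be one of the $k$ steps of $y$. We have $\|A_z(x')-A_z(y)\|\le(Z+2)|x'-y|$ for $z\in\Omega$. By the variation of constants formula, Lemma \ref{lem-spectrum}(3) and Gronwall's inequality, the development over $[s,t]$ has norm at most
\[
C\exp\Big(r\int_s^t\re\mu(z,y)+rC(Z+2)\int_s^t|x'-y|\Big).
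\]
Multiplying over the steps, we obtain
\[
\frac1r\log\|W_z(r)\|\le\re\Lambda(z)+\eta+C(Z+2)\eta+\frac{k\log C}{r}
\]
for all $z\in\Omega$. Now let $r\to\infty$ and then $\eta\to0$.
\qed

We can now prove the main result.

\begin{thm}\label{thm-main}
Let $\gamma$ be a reduced curve in a real Banach space. Then, for any choice of reasonable norms on the tensor powers,
\[
\lim_{n\to\infty}\big(n!\,\|S_n(\gamma)\|\big)^{1/n}=l(\gamma).
\]
\end{thm}
\proof
By \eqref{eq-sandwich}, it suffices to show that $a_n^{1/n}\to l(\gamma)$, where $a_n=a_n(\gamma)$. We can assume that $\gamma$ is not constant. Let
\[
L^*=\sup_{n\ge1}a_n^{1/n}\le l(\gamma).
\]

We show first that $L^*=l(\gamma)$. Fix an inscribed polygon of length $P$ and a number $Z\ge1$, and use the notation introduced above. Let $(r_i)$ be the sequence given by Theorem \ref{thm-hilbert} for the curve $x$, and put
\[
w_i(z)=\frac1{r_i}\log\|W_z(r_i)\|-\re\Lambda(z).
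\]
These functions are continuous on $\Omega$ and subharmonic in its interior. By Lemma \ref{lem-upper}, there are numbers $\eta_i\to0$ with $w_i\le\eta_i$ on $\Omega$. By Theorem \ref{thm-hilbert} and \eqref{eq-Lambda}, we have $w_i(0)\to0$.

Let $\Delta$ be the closed disc of radius $\rho/2$ about $Z$. Let $\omega>0$ be the harmonic measure of $\partial\Delta$ at the point $0$ in the domain obtained by removing $\Delta$ from the interior of $\Omega$. The maximum principle gives
\[
w_i(0)\le\omega\max_\Delta w_i+(1-\omega)\eta_i .
\]
Hence there are points $z_i\in\Delta$ with $\liminf_i w_i(z_i)\ge0$. By \eqref{eq-Lambda}, it follows that
\[
\liminf_{i\to\infty}\frac1{r_i}\log\|W_{z_i}(r_i)\|\ge ZP-\sigma .
\]
On the other hand, Lemma \ref{lem-coefficients} gives $\|W_{z_i}(r_i)\|\le\exp\big(r_i(Z+1+|c|)L^*\big)$. Therefore
\[
(Z+1+|c|)\,L^*\ge ZP-\sigma .
\]
The numbers $|c|$ and $\sigma$ do not depend on $Z$. Letting $Z\to\infty$, we get $L^*\ge P$. Since the polygon was arbitrary, $L^*=l(\gamma)$.

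It remains to replace the supremum by a limit. For this we need that $a_n>0$ for all large $n$. This is the non-vanishing property of \cite{BG19}, and it has a short proof in our setting. By Proposition \ref{prop-super}, the non-empty set $\{n:a_n>0\}$ is closed under addition. So it is enough to show that its greatest common divisor $q$ is $1$. By Lemma \ref{lem-coefficients}, the series of $W_0(\lambda)$ contains only powers of $\lambda^q$, and thus
\[
W_0(e^{2\pi i/q}\lambda)=W_0(\lambda).
\]
If $q\ge3$, then \eqref{eq-strip} yields $\log\|W_0(r)\|\le\sigma r\,|\cos(2\pi/q)|$ for all $r>0$, which contradicts Theorem \ref{thm-hilbert}. If $q=2$, then $W_0(r)=W_0(-r)=JW_0(r)J$. So $J$ fixes the point $W_0(r)o$ of $\IH$, and this point must be $o$. By \eqref{eq-distance}, we get $\|W_0(r)\|=1$ for all real $r$, again a contradiction. Hence $q=1$.

Choose $n_0$ such that $a_n>0$ for $n\ge n_0$, and fix any $k$ with $a_k>0$. Every $n\ge n_0$ can be written as $jk+p$ with $n_0\le p<n_0+k$, and then $a_n\ge a_k^j\,a_p$ by Proposition \ref{prop-super}. Therefore $\liminf_n a_n^{1/n}\ge a_k^{1/k}$. Taking the supremum over $k$, we conclude that $a_n^{1/n}\to L^*=l(\gamma)$.
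\qed

Finally, we spell out the result in coordinates. For a curve $\gamma$ in $\IR^d$ and a word $w$ of length $n$ over $\{1,\dots,d\}$, let $S_w(\gamma)$ be the corresponding coordinate of $S_n(\gamma)$. By \cite{HL10}, among the curves with the same signature as $\gamma$ there is one of minimal Euclidean length, unique up to translation and reparametrization. We denote it by $\bar\gamma$.

\begin{cor}\label{cor-coordinates}
Let $\gamma$ be any curve of finite length in $\IR^d$, and let $w$ range over the words of length $n$. As $n\to\infty$, the three sequences
\[
\Big(n!\sum_w|S_w(\gamma)|\Big)^{1/n},\qquad
\Big(n!\Big(\sum_w S_w(\gamma)^2\Big)^{1/2}\Big)^{1/n},\qquad
\Big(n!\max_w|S_w(\gamma)|\Big)^{1/n}
\]
converge to the length of $\bar\gamma$ in the sum norm, in the Euclidean norm and in the maximum norm, respectively.
\end{cor}
\proof
The curve $\bar\gamma$ is reduced, and this property does not depend on the norm of $\IR^d$. The three expressions use the projective norm over $\ell^1_d$, the Hilbert--Schmidt norm over $\ell^2_d$ and the injective norm over $\ell^\infty_d$. Thus Theorem \ref{thm-main} applies to each of them.
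\qed

\end{document}
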